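\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\bT}{\mathbb T}\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}
\newcommand{\m}{\mathfrak m}\newcommand{\M}{\mathfrak M}\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\ve}{\varepsilon}\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\lb}{[\![}\newcommand{\rb}{]\!]}
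\newcommand{\red}{\mathrm{red}}\newcommand{\tors}{\mathrm{tors}}\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\cone}{cone}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\title[Eisenstein $R=\bT$ via depth bounds]{Eisenstein $R=\bT$ over totally real fields via depth bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hsu, Wake and Wang-Erickson conjectured that the Eisenstein Hecke algebra of weight two and squarefree level is a Galois pseudodeformation ring. We study this question over any totally real field $F$ of degree $d$, for $p\ge5$ unramified in $F$. We prove that $R=\bT$ whenever at least $d$ of the Atkin--Lehner signs are $-1$. The case $d=1$ is their conjecture. The bound is optimal for every $F\ne\Q$: when the level consists of $d-1$ primes of sign $-1$ and norm $1$ modulo $p$, we show that $R=\bT$ if and only if a regulator of units is nonzero modulo $p$. We also compute the index of the Eisenstein ideal.
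\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Let $F$ be a totally real field of degree $d$, let $p\ge5$ be unramified in $F$, and let $\omega$ be the mod $p$ cyclotomic character. Fix a squarefree ideal $\n$ prime to $p$ and signs $\ve=(\ve_v)_{v\mid\n}$. Two rings are attached to these data and to $\omega\oplus1$. One is the Eisenstein Hecke algebra $\bT$ of Hilbert modular forms of parallel weight $2$. The other is the unramified-or-Steinberg pseudodeformation ring $R$ of Wake and Wang-Erickson. There is a surjection $R\onto\bT$.

For $F=\Q$, Hsu, Wake and Wang-Erickson conjecture that this map is always an isomorphism \cite[\S1.3]{HWWE}. They prove this for certain levels with two prime factors, when $R/pR$ has dimension $3$. The difficulty is that $\bT$ need not be Gorenstein, which puts it out of reach of Wiles's numerical criterion.

Write $q_v$ for the norm of a prime $v$. We call $v\mid\n$ \emph{critical} if $\ve_v=-1$ and $q_v\equiv1\pmod p$.

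\begin{thm}\label{thm:main}
Assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item There are at least $d$ critical primes.
\item Some $v\mid\n$ has $\ve_v=-1$ and $q_v\not\equiv1\pmod p$.
\item The degree $d$ is odd, $\n$ is a critical prime, and $p\nmid\zeta_F(-1)$.
\end{enumerate}
Then $R\onto\bT$ is an isomorphism. In particular, this holds whenever at least $d$ of the signs are $-1$.
\end{thm}

In cases (a) and (b), nothing is assumed about class groups, Selmer groups or the rank of $\bT$. For $F=\Q$ the theorem proves the conjecture for all $p\ge5$ and all squarefree levels prime to $p$. Over other fields, the dependence on $d$ cannot be removed.

\begin{thm}\label{thm:sharp}
Let $d\ge2$, and let $\n$ be a product of $d-1$ critical primes, with residue fields $k_v$. Then $R\onto\bT$ is an isomorphism if and only if
\begin{equation}\label{eq:reg}
\cO_F^\times\otimes\F_p\longrightarrow\bigoplus_{v\mid\n}k_v^\times\otimes\F_p
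\end{equation}
is an isomorphism.
\end{thm}

By Chebotarev's theorem, both outcomes occur for infinitely many $\n$. So the literal analogue of the conjecture is false over every $F\ne\Q$.

\begin{eg}
Take $p=5$, $\n=(11)$ and all signs $-1$, with $F$ real quadratic and unramified at $5$. If $11$ splits, then $R=\bT$. If $11$ is inert, every unit has order dividing $24$ in $\F_{121}^\times$. Then \eqref{eq:reg} is zero, and $R\neq\bT$.
\end{eg}

\subsection{Setup}
We exclude throughout the case in which $F=\Q$ and no sign is $-1$, since there is then no holomorphic Eisenstein series. Let $\kappa$ be the $p$-adic cyclotomic character and $\Cl$ the $p$-part of the class group of $F$.

\subsubsection{The Hecke algebra}
Fix $\overline\Q_p\simeq\mathbb C$. Consider holomorphic Hilbert eigenforms $f$ of parallel weight $2$, level $\Gamma_0(\n)$, trivial central character and Atkin--Lehner signs $\ve$, such that $a_v(f)\equiv1+q_v$ modulo the maximal ideal of $\overline\Z_p$ for all $v\nmid\n p$. Let $\bT\subset\prod_f\overline\Q_p$ be the $\Z_p$-algebra generated by the elements $T_v=(a_v(f))_f$ for $v\nmid\n p$. (These forms are ordinary, so the operators above $p$ also lie in $\bT$, as in \cite[\S4.1]{WWE21}.) Let $\bT^0$ be the cuspidal quotient, and let $I^0\subset\bT^0$ be generated by the $T_v-1-q_v$.

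The Eisenstein series among the $f$ have Galois representations $\kappa\chi\oplus\chi^{-1}$, and every character $\chi$ of $\Cl$ occurs \cite[\S3]{Sh}.

\subsubsection{The pseudodeformation ring}
Let $\lambda_v$ be the unramified character of $G_v$ sending Frobenius to $-\ve_v$. A Cayley--Hamilton representation $\rho$ with determinant $\kappa$ is \emph{unramified-or-Steinberg} at $v\mid\n$ if
\begin{equation}\label{eq:US}
\big(\rho(g)-\lambda_v\kappa(g)\big)\big(\rho(g')-\lambda_v(g')\big)=0
\end{equation}
for all $g,g'\in G_v$ of which at least one lies in inertia. The ring $R$ is universal for pseudodeformations of $\omega\oplus1$ that come from a Cayley--Hamilton representation which has determinant $\kappa$, is finite flat above $p$, satisfies \eqref{eq:US} at each $v\mid\n$, and is unramified at the other finite places. The construction in \cite{WWE19} and \cite[\S3]{WWE21} applies over any $F$. For $F=\Q$ this is the ring of \cite{HWWE}.

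\subsubsection{Earlier work}
Over $\Q$, the ring $\bT^0$ of prime level is the subject of Mazur's paper \cite{Ma}. It was related to deformation rings by Calegari and Emerton \cite{CE} and by Wake and Wang-Erickson \cite{WWE20}. Several complete intersection cases of squarefree level are proved in \cite{WWE21}, and the non-Gorenstein cases mentioned above in \cite{HWWE}. Prime-power level is treated in \cite{LMP}, and \cite{HPWE} formulates a broader conjecture over $\Q$.

For $F$ abelian over $\Q$, the finiteness of $R$ and the modularity of its points follow from work of Skinner and Wiles \cite{SW} and Pan \cite[Thm.~5.1.1]{Pan}. Dotto and Thorne \cite{DT} prove modularity over all totally real fields when the ratio of the residual characters is nontrivial on $G_{F(\zeta_p)}$. This excludes $\omega\oplus1$, although they announce that an argument removing the restriction will appear. Results of this kind do not detect nilpotents or torsion in $R$.

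\subsection{Further results}
The first step toward the theorems above holds at every level. We prove it directly, since we need finiteness as well as modularity.

\begin{thm}\label{thm:generic}
For all $\n$ and $\ve$, the ring $R$ is finite over $\Z_p$, and the kernel of $R\onto\bT$ is the torsion subgroup $R_\tors$.
\end{thm}

Our description of $R$ also measures the congruences between cusp forms and the Eisenstein series.

\begin{thm}\label{thm:index}
Under any of the hypotheses of Theorem \ref{thm:main},
\[
\bT^0/I^0\cong\Z_p\Big/\Big(\zeta_F(-1)\prod_{v\mid\n}(1+\ve_vq_v)\Big).
\]
\end{thm}

For $F=\Q$ this is due to Mazur \cite{Ma} and Ohta \cite{Oh}. Over totally real fields, Martin \cite{Mar} constructed such congruences from the mass formula for definite quaternion algebras.

\subsection{The method}
The ring $R$ is the weight zero part of a graded ring $S$ of matrix entries. We present $S$ by local relations and tensor the free resolutions of the local deformation rings, obtaining a complex $K$ with $H_0(K)=S$. This complex need not be acyclic. However, the weights in its local cohomology are bounded by Euler characteristics, which do not depend on the size of any Selmer group. The use of weights in local cohomology comes from invariant theory; see \cite{VdB}.

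We apply these bounds twice. First, they show that the irreducible locus of a patched pseudodeformation space is connected, which leads to Theorem \ref{thm:generic}. Propagating modularity along a connected space is the strategy of \cite{SW}, and patching in two stages is the idea of \cite{DT}. Patching with ultrafilters at a prime of dimension one follows \cite{Pan,NT}, building on Scholze. Sequences of places are treated as single places in \cite{Sw}.

Second, the bounds control the torsion in $R$. Here $K$ has one relation too many, because local invariants sum to zero. This reciprocity law gives a cycle $z\in K_1$, and we study the differential $\partial+z$, a variant of Tate's process of killing cycles. Each critical prime improves a degree bound for this complex by one, and $d$ such primes force the torsion to vanish. Proposition \ref{prop:tors} describes $R_\tors$ at every level, but we evaluate it only in the cases stated above.

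\subsection{Organization of the paper}
Section \ref{sec:graded} constructs $S$ and $K$. Section \ref{sec:patch} proves Theorem \ref{thm:generic}. Section \ref{sec:tors} describes $R_\tors$, and Section \ref{sec:proofs} proves the other theorems.

\subsection{Notation and conventions}
Fix a complex conjugation $\sigma_\infty$. For $v\nmid p$, let $\sigma_v\in G_v$ lift arithmetic Frobenius and let $\tau_v$ lift a generator of tame inertia. Put $d_v=[F_v:\Q_p]$ for $v\mid p$, and $d_v=0$ otherwise. We write $H_j=H^{-j}$, and $\Gamma_\fa$ for \emph{derived} local cohomology, computed by the \v Cech complex. The dimension of a prime $\p\subset A$ means $\dim A/\p$.

We use Poitou--Tate duality, the Jacquet--Langlands correspondence, soluble base change and descent, and local-global compatibility for Hilbert modular forms at all finite places (see \cite{Sk}) without further comment.

\section{Graded deformation theory}\label{sec:graded}

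\subsection{Lifts to graded rings}
Give finitely many variables $x_i,b_j,c_k$ the \emph{weights} $0,1,-1$. We call the span $P=\bigoplus_wP_w$ of the homogeneous elements of $\Z_p\lb x,b,c\rb$ a \emph{free} graded ring. It is finitely generated over the complete Noetherian local ring $(P_0,\m)$. Its only maximal homogeneous ideal is $\M=(p,x,b,c)$, and $P_\M$ is regular.

A \emph{graded local ring} is a nonzero graded quotient $A$ of a free one. A \emph{lift} over $A$ of a local or global Galois group is a continuous homomorphism to the units of
\[
E(A)=\begin{pmatrix}A_0&A_1\\A_{-1}&A_0\end{pmatrix}
\]
that has determinant $\kappa$ and reduces to $\diag(\omega,1)$. Global lifts are required to send $\sigma_\infty$ to $\diag(-1,1)$. Lifts factor through a fixed topologically finitely generated group, so there is a universal one, whose ring is topologically generated by matrix entries.

A \emph{deformation problem} consists of a finite set $\Sigma$ of finite places, containing those above $p$, and a condition at each $v\in\Sigma$. Above $p$ the condition is finite flatness. Elsewhere it is one of the following:
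\begin{itemize}
\item unramified, in which case we call $v$ \emph{auxiliary};
\item unramified-or-Steinberg with a sign $\ve_v$;
\item \emph{Steinberg}, meaning \eqref{eq:US} with $\ve_v=-1$ together with $\tr\rho(\sigma_v)=1+q_v$;
\item unrestricted.
\end{itemize}
The last two are allowed only when $q_v\equiv1\pmod p$, and are used only in Section \ref{sec:patch}. Put $G=G_{F,\Sigma}$. Until \S\ref{ss:red}, $R$ denotes the pseudodeformation ring of an arbitrary problem. The idempotents $(1\mp\sigma_\infty)/2$ make its universal Cayley--Hamilton algebra a generalized matrix algebra $\sm RBCR$, with $B$ and $C$ finite over $R$.

\begin{lem}
Lifts of $G$ satisfying the conditions are represented by a graded local ring $S$ with $S_0=R$, $S_1=B$ and $S_{-1}=C$.
\end{lem}
\begin{proof}
Let $S=\mathrm{Sym}_R(B\oplus C)/(b\otimes c-bc)$. Its pieces of weights $0,\pm1$ are as stated, by \cite[Props.~1.3.9 and 1.3.13]{BC}. Graded maps $S\to A$ correspond to maps of generalized matrix algebras $\sm RBCR\to E(A)$. By the universal property of the source, these correspond to the required lifts.
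\end{proof}

The ring $R$ is topologically generated by traces. Its quotient $R^\red=R/BC$ represents diagonal lifts. If finitely many $p$-adic representations with residual semisimplification $\omega\oplus1$ satisfy the conditions, then so does the algebra generated by the image of their product. This gives the maps from $R$ to the Hecke algebras used below.

\subsection{Local deformation rings}\label{ss:local}
Write the universal ring for lifts of $G_v$ as $P_v/I_v^u$, with $P_v$ free on a minimal set of variables. The condition at $v$ defines a quotient $S_v=P_v/I_v$. Put $h_v(w)=\dim H^2(G_v,\F_p(w))$. The number of variables of weight $w\in\{0,\pm1\}$ in $P_v$ is
\[
\dim Z^1(G_v,\F_p(w))=1+d_v+h_v(w).
\]
We describe the minimal graded free resolution $K_v$ of $S_v$ over $P_v$.

\subsubsection{Places above $p$}
The completion of $S_v$ is the usual framed flat deformation ring with determinant $\kappa$. Indeed, conjugation by $\diag(t,1)$ turns a framed deformation over an Artinian ring $A$ into a lift over $\bigoplus_w\m_A^{|w|}t^w$. By Fontaine--Laffaille theory, that ring is formally smooth over $\Z_p$ of relative dimension $3+d_v$ \cite[\S2.4.1]{CHT}. So $S_v$ is free.

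Coboundaries, unramified characters and Kummer classes of units give $1$, $1$ and $1+d_v$ variables of weights $-1$, $0$ and $1$, and these must be all. Hence $K_v$ is a Koszul complex with $h_v(w)+d_v$ generators of weight $w$ for $w=-1,0$, and $h_v(1)$ generators of weight $1$.

\subsubsection{Auxiliary and non-critical places}
For $v\nmid p$, put $q=q_v$. A lift is a pair $\Phi=\rho(\sigma_v)$, $\Theta=\rho(\tau_v)$ with $\Phi\Theta=\Theta^q\Phi$. In terms of $N=\Theta-1$, condition \eqref{eq:US} reads
\begin{equation}\label{eq:USmatrix}
N^2=0,\qquad(\Phi+\ve_vq)N=0,\qquad N(\Phi+\ve_v)=0.
\end{equation}
These equations imply $\Phi\Theta=\Theta^q\Phi$.

Suppose that $q\not\equiv1\pmod p$. There is a unique matrix $\sm1\beta\gamma1\equiv1$ that conjugates $\Phi$ to a diagonal matrix $\diag(u,q/u)$. The elements $u-q$, $\beta$, $\gamma$ are free variables. In this basis \eqref{eq:USmatrix} becomes
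\begin{equation}\label{eq:hyp}
\begin{aligned}
N&=\sm0{b'}00,&(u-q)b'&=0&&\text{if }\ve_v=-1,\\
N&=\sm00{c'}0,&(u+1)c'&=0&&\text{if }\ve_v=+1.
\end{aligned}
\end{equation}
If $q\equiv1\pmod p$ and $\ve_v=+1$, then $N=0$.

So at these places, and at auxiliary ones, $S_v$ is free or a hypersurface, with one more variable than relations in each of the weights $0,\pm1$. Hence $K_v$ is a Koszul complex with $h_v(w)$ generators of weight $w$.

\subsubsection{Critical places}
For any $v$ with $q\equiv1\pmod p$ we have $h_v(w)=1$. As variables of $P_v$ we take the entries of $X=\sm abc{-a}$ and $Y=\sm{a'}{b'}{c'}{-a'}$, where
\[
\Phi=t+X,\qquad t=\sqrt{q-\det X},\qquad\Theta=\sqrt{1-\det Y}+Y.
\]
Put $h=(q-1)/2$. The entries of $\Phi\Theta-\Theta^q\Phi$ generate $I_v^u$ and lie in $\M^2$. The entry of weight $1$ is
\begin{equation}\label{eq:rv}
r_v\equiv2\big((a-h)b'-ba'\big)\pmod{\M^3}.
\end{equation}

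For critical $v$, the conditions \eqref{eq:USmatrix} are equivalent to
\begin{equation}\label{eq:crit}
\det Y=0,\qquad XY=hY.
\end{equation}
To see this, note that $N^2=(\tr\Theta-2)\Theta$. So $N^2=0$ means $\det Y=0$, and then $N=Y$. The other two equations are $XY=(q-t)Y$ and $YX=(1-t)Y$. Since $XY+YX=\tr(XY)$, they imply $XY=hY$. Conversely, $XY=hY$ gives $YX=-hY$ and $t^2Y=(1+h)^2Y$, hence $tY=(1+h)Y$, and both equations follow.

The ideal of \eqref{eq:crit} is generated by the $4\times4$ Pfaffians of
\begin{equation}\label{eq:pf}
\begin{pmatrix}0&h&a&b&c\\-h&0&a'&b'&c'\\-a&-a'&0&b'&-c'\\-b&-b'&-b'&0&2a'\\-c&-c'&c'&-2a'&0\end{pmatrix}.
\end{equation}
Modulo $p$, its zero set consists of the pairs with $Y=0$ and the pairs with $Y$ nilpotent and $X$ a multiple of $Y$. So the ideal has height $3$.

By the theorems of Buchsbaum and Eisenbud \cite[Thms.~2.1 and 4.1]{BE}, $K_v$ is then the Pfaffian complex, and it is a graded-commutative differential algebra. It has basis $1$; $e_1,\dots,e_5$; $f_1,\dots,f_5$; $g$, in degrees $0,1,2,3$. Up to signs, $\partial e_i$ is the Pfaffian omitting the index $i$, the middle differential is \eqref{eq:pf}, and $e_if_j=\delta_{ij}g$. The coefficients of $e_ie_j$ are, up to sign, entries of \eqref{eq:pf}, so they lie in $\M$. The product is homogeneous for the following weights:
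\[
e_5,f_4:\ 1,\qquad e_4,f_5:\ -1,\qquad\text{all other basis elements}:\ 0.
\]
Note that $\partial e_5=\pm((a-h)b'-ba')$, and that the coefficient of $e_4$ in $\partial f_5$ is $\pm2a'$.

\subsubsection{Two determinantal rings}
At a Steinberg place, $I_v$ is generated by \eqref{eq:crit} and $\det(X+h)$. These are the $2\times2$ minors of the $2\times4$ matrix $(X+h\mid Y)$. We will also use the \emph{commuting ideal} $(XY-YX)$, generated by the minors of the $2\times3$ matrix with rows $(a,b,c)$ and $(a',b',c')$.

Over a field that is a $\Z_p$-algebra, these ideals define schemes $V_v\subset\mathbb A^6$. Where the matrix is nonzero, $V_v$ is open in an affine space bundle over $\mathbb P^1$, of total dimension $3$ in the first case and $4$ in the second. The matrix vanishes at one point at most. Thus the Eagon--Northcott complex is a resolution $K_v$, of length $3$ and $2$ respectively, and $V_v$ is Cohen--Macaulay and geometrically normal.

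In both cases the basis elements of $K_v$ have weights in $\{0,\pm1\}$. For the commuting ideal the weights are $0$; $0,\pm1$; $0,0$. In the Steinberg case the matrix is a map $V\oplus V\to V$, where $V$ has weights $\pm\frac12$. The terms of positive degree are $\bigwedge^{2+i}(V\oplus V)\otimes(\mathrm{Sym}^iV)^*$ for $i=0,1,2$, which gives the claim.

\subsection{A presentation by local relations}\label{ss:pres}
Adding auxiliary places does not change $S$. By Chebotarev's theorem, we may add enough of them that
\begin{enumerate}[label=($\Sigma$\arabic*)]
\item $H^1(G,\F_p(j))\to\bigoplus_{v\in\Sigma}H^1(G_v,\F_p(j))$ is injective for $j=0,1,2$;
\item $B$ is generated by the upper right entries of $\rho(\sigma_v)$ for auxiliary $v$ with $q_v\equiv1\pmod p$.
\end{enumerate}
For ($\Sigma$2), note that $B/\m B$ is dual to a subspace of $H^1(G,\F_p(1))$, and that restriction to $F(\zeta_p)$ is injective on this group. Property ($\Sigma$1) persists when $\Sigma$ grows. Property ($\Sigma$2) is needed only in Section \ref{sec:tors}.

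Write the universal ring for all lifts of $G$ as $P/J^u$, with $P$ free on a minimal set of variables. Let $n_-,n_0,n_+$ be the numbers of variables of each weight. Choose graded maps $\phi_v:P_v\to P$ that induce restriction to $G_v$.

The obstruction to extending the universal local lift to $P_v/\M I_v^u$ has a weight one component in $H^2(G_v,\F_p(1))\otimes(I_v^u/\M I_v^u)_1$. Let $o_v\in(I_v^u)_1$ represent its local invariant. The following is a graded form of the local-to-global principle of B\"ockle \cite{Bo}.

\begin{prop}\label{prop:pres}\leavevmode
\begin{enumerate}
\item $J^u=\sum_v\phi_v(I_v^u)P$, and so $S=P/\sum_v\phi_v(I_v)P$.
\item $n_-=d+\sum_vh_v(-1)$, $\ n_0=1+\sum_vh_v(0)$, and $n_+=d-1+\sum_vh_v(1)$.
\item The element $o_v$ spans $(I_v^u/\M I_v^u)_1$, and $\sum_v\phi_v(o_v)\in\M J^u$.
\end{enumerate}
\end{prop}
\begin{proof}
A nonzero functional on $(J^u/\M J^u)_w$ defines a graded extension of $P/J^u$ by $\F_p$. It has no section, since $P$ is minimal. So the universal lift does not extend to it: an extension could be conjugated to be diagonal at $\sigma_\infty$, and would then give a section. Thus $|w|\le1$, and the obstruction in $H^2(G,\F_p(w))$ is nonzero.

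If the functional kills every $\phi_v(I_v^u)$, this obstruction is locally trivial. That is impossible by ($\Sigma$1) and Poitou--Tate duality. Nakayama's lemma now gives (1).

The same argument over $G_v$ shows that no nonzero functional on $(I_v^u/\M I_v^u)_1$ kills $o_v$. The elements $\phi_v(o_v)\in J^u/\M J^u$ are the local invariants of the global obstruction class, so their sum is zero. This proves (3).

The number of variables of weight $w$ is $\dim H^1(G,\F_p(w))$. By Poitou--Tate duality, $\dim H^2(G,\F_p(w))$ equals $\sum_vh_v(w)$ for $w=-1,0$, and is one less for $w=1$. Here we use $\omega^2\ne1$. The global Euler characteristic formula gives (2).
\end{proof}

Suppose now that there are no unrestricted places, or that each is given the commuting ideal in place of $I_v$. Let $\nu$ be their number. Let $s$ be the total number of critical, Steinberg and unrestricted places. Define
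\[
K=\bigotimes_{v\in\Sigma}\big(K_v\otimes_{P_v,\phi_v}P\big).
\]
The homology of $K$ is a module over $H_0(K)$, which is $S$ when $\nu=0$.

Let $K'$ be the product of the factors at the places not counted by $s$. It is a Koszul complex, with $r_-,r_0,r_+$ generators of the three weights, say. By \S\ref{ss:local} and Proposition \ref{prop:pres},
\begin{equation}\label{eq:count}
n_-=r_-+s,\qquad n_0=r_0+s+1-d,\qquad n_+=r_++s+d-1.
\end{equation}

\subsection{Weights in local cohomology}
From now on $b$ and $c$ denote the lists of variables of $P$ of weights $1$ and $-1$. Put $\fb=(p,x,b)$ and $\fc=(p,x,c)$. The next lemma holds for any choice of graded maps $\phi_v$.

\begin{lem}\label{lem:wt}
Up to quasi-isomorphism:
\begin{enumerate}
\item $\Gamma_bK$ lies in weights $\le1-d$;
\item $\Gamma_cK$ lies in weights $\ge0$, and $(\Gamma_cK)_0$ is a complex of finite free modules over $P/(b,c)=\Z_p\lb x\rb$ in homological degrees $\ge0$;
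\item $\Gamma_\M K$ lies in homological degrees $\le-1-\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
The complex $\Gamma_bP$ has cohomology only in degree $n_+$, in weights $\le-n_+$. Likewise $\Gamma_cP$ has cohomology only in degree $n_-$, in weights $\ge n_-$. Its piece of weight $n_-$ is $\Z_p\lb x\rb\cdot\prod_kc_k^{-1}$.

The basis elements of $K$ have weights between $-r_--s=-n_-$ and $r_++s=n_++1-d$. Those of weight $-n_-$ have degree at least $n_-$. This proves (1) and (2). By \eqref{eq:count}, $K$ has length $\dim P_\M-1-\nu$, which proves (3).
\end{proof}

Since $V(\fb)\cap V(\fc)=V(\M)$ and $V(\fb)\cup V(\fc)=V(\m P)$, there is a Mayer--Vietoris triangle
\begin{equation}\label{eq:MV}
\Gamma_\M\longrightarrow\Gamma_\fb\oplus\Gamma_\fc\longrightarrow\Gamma_\m.
\end{equation}
As $\Gamma_\fb=\Gamma_\m\Gamma_b$ and $\Gamma_\fc=\Gamma_\m\Gamma_c$, it gives
\begin{equation}\label{eq:cone}
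\Gamma_\m\cone(\Gamma_c\to\mathrm{id})\simeq\cone(\Gamma_\M\to\Gamma_\fb).
\end{equation}

\subsection{The reducible locus}\label{ss:red}
Return to the ring $R$ of the introduction. Let $\lambda:R\to\Z_p$ correspond to $\kappa\oplus1$.

\begin{lem}\label{lem:red}\leavevmode
\begin{enumerate}
\item $R^\red$ is finite over $\Z_p$, and $R^\red[1/p]=\Q_p[\Cl]$.
\item $C\otimes_RR^\red$ is a finite group.
\item The order of $C\otimes_{R,\lambda}\Z_p$ is the $p$-part of $\zeta_F(-1)\prod_{v\mid\n}(1+\ve_vq_v)$. In case (c) of Theorem \ref{thm:main}, $C$ is a cyclic $R$-module.
\end{enumerate}
\end{lem}
\begin{proof}
A diagonal lift $\kappa\chi\oplus\chi^{-1}$ is flat if and only if $\chi$ is unramified above $p$. So $R^\red$ is a quotient of the group ring of the $p$-part of the ray class group modulo $\n$. Over a field, $N^2=0$ forces $\chi$ to be unramified at $\n$. This proves (1).

Recall that for any number field $F'$ and any finite set $\Sigma'$ containing the places above $p$, the group $H^2(G_{F',\Sigma'},\Z_p(2))$ is $K_2(\cO_{F'}[1/\Sigma'])\otimes\Z_p$, and is finite (Tate \cite{Ta} and Garland).

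At the point $\chi$ of $R^\red[1/p]$, the dual of the fibre of $C$ embeds in $H^1(G,\kappa^{-1}\chi^{-2})$. The classes that occur are trivial above $p$, because the connected--\'etale sequence splits the corresponding extensions. The local groups $H^1$ away from $p$ vanish. The group of locally trivial classes is dual to a subgroup of $H^2(G,\kappa^2\chi^2)$, which is zero by the finiteness just recalled. This proves (2).

Put $W=\Q_p/\Z_p(-1)$. For $v\nmid p$, evaluation at $\tau_v$ identifies $H^1(G_v,W)$ with $W[q_v^2-1]$. By \eqref{eq:USmatrix}, the dual of $C\otimes_\lambda\Z_p$ is the group of classes in $H^1(G,W)$ that are killed by $1+\ve_vq_v$ at each $v\mid\n$ and are trivial at the other $v\in\Sigma$.

The group $H^1(G,\Z_p(2))$ has rank zero because $F$ is totally real, and is torsion-free because $\omega^2\ne1$. So it vanishes, and Poitou--Tate duality shows that $H^1(G,W)\to\bigoplus_vH^1(G_v,W)$ is onto. The kernel is dual to the kernel of the tame symbols on $H^2(G,\Z_p(2))$, which is $K_2(\cO_F)\otimes\Z_p$. By the odd part of the Birch--Tate formula \cite{Wi}, its order is the $p$-part of $\zeta_F(-1)$. This gives the order in (3). In case (c) the group is cyclic, and so $C$ is cyclic by Nakayama's lemma.
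\end{proof}

\section{Finiteness and modularity}\label{sec:patch}

Until \S\ref{ss:generic}, assume that $d\ge4$ is even. Fix a deformation problem satisfying ($\Sigma$1) that is Steinberg at a set $\mathcal S$ of even cardinality and unramified at the other places away from $p$. We denote its pseudodeformation ring by $R_\emptyset$.

\subsection{Patched deformation rings}
Fix a non-principal ultrafilter on $\mathbb N$. Limits in $n$, and the words ``almost all $n$'', refer to it.

A \emph{Taylor--Wiles set} is a finite set $Q$ of sequences $v=(v_n)$ of places outside $\Sigma$, distinct for each $n$, with $q_{v_n}\equiv1\pmod p$ and $\lim q_{v_n}=1$ in $\Z_p$. Put $Q_n=\{v_n:v\in Q\}$. Let $S_{Q_n}$ and $R_{Q_n}$ be the rings obtained by adding $Q_n$ to $\Sigma$ as unrestricted places.

Proposition \ref{prop:pres} presents all the $S_{Q_n}$ as quotients of one free ring $P$. Each $P_w$ is compact, so the maps $\phi_v$ have limits. For $v\in Q$, the generators of $I_{v_n}^u$ converge to generators of the commuting ideal. The limiting maps therefore define a complex $K$ as in \S\ref{ss:pres}, with $\nu=|Q|$. Put
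\[
S_Q=H_0(K),\qquad R_Q=(S_Q)_0.
\]
For each $k$ we have $S_Q/\M^k=S_{Q_n}/\M^k$ for almost all $n$. Thus these rings do not depend on the presentations, and $Q\subset Q'$ gives a surjection $R_{Q'}\onto R_Q$. Let $Z_Q=V(BC)\subset\Spec R_Q$, and let $U_Q$ be its complement.

Let $G_n$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\zeta_p)$ unramified outside $\Sigma\cup Q_n$. The $G_n$ are quotients of one finitely generated free profinite group. Let $G_Q$ be the inverse limit of those finite quotients of the free group that factor through $G_n$ for almost all $n$. Then:
\begin{itemize}
\item for a finite $G_Q$-module of $p$-power order, the $1$-cocycles on $G_Q$ are the $1$-cocycles on $G_{F,\Sigma\cup Q_n}$, for almost all $n$;
\item $G_Q$ carries the character $\kappa$, a lift over $S_Q$, and limits $\sigma_v,\tau_v$ for $v\in\mathcal S\cup Q$;
\item by Chebotarev's theorem, each $g\in\ker\kappa\subset G_Q$ is the limit of the Frobenius elements of a sequence $v$ that can be added to $Q$.
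\end{itemize}

Let $\p\in U_Q$ have dimension one. Choose $b_0\in B$ and $c_0\in C$ with $\beta=b_0c_0\notin\p$. Then
\begin{equation}\label{eq:torsor}
S_Q[1/\beta]=R_Q[1/\beta][b_0^{\pm1}].
\end{equation}
Send $b_0$ to a suitable element of a finite extension $L$ of the local field $k(\p)$. Since $BC\subset\m$, we obtain a map $S_Q\to\cO=\cO_L$ that carries $\M$ into the maximal ideal $(\varpi)$. Let $\rho_\p:G_Q\to\mathrm{GL}_2(\cO)$ be the resulting representation. We call $g$ \emph{regular} at $\p$ if $\rho_\p(g)$ has distinct eigenvalues.

\begin{lem}\label{lem:image}
The group $\rho_\p(\ker\kappa)$ is Zariski dense in $\mathrm{SL}_2$, and regular elements are dense in $\ker\kappa$. The same holds for primes of dimension one outside $V(BC)$ in any of the rings of Section \ref{sec:graded}.
\end{lem}
\begin{proof}
Neither eigenline of $\sigma_\infty$ is stable, so $\rho_\p$ is absolutely irreducible. It is not induced, since $\omega\oplus1$ has no nontrivial quadratic self-twist. So its image preserves no point or pair of points of $\mathbb P^1$.

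Every infinite proper algebraic subgroup of $\mathrm{PGL}_2$ preserves a point or a pair of points. So does every finite subgroup that has a normal $p$-subgroup with cyclic quotient. The projective image is therefore Zariski dense, and taking commutators gives the first claim. Every coset of an open subgroup of $\ker\kappa$ then has Zariski dense image in $\mathrm{SL}_2$, and so contains a regular element.
\end{proof}

\subsection{Connectedness of the irreducible locus}
We use the following consequence of Greenlees--May duality \cite{GM}. Let $(A,\m)$ be a complete Noetherian local ring, and $\mathcal Y$ a bounded derived $\m$-complete complex. Examples are complexes with finitely generated homology and Matlis duals of complexes with $\m$-power torsion homology. For every finitely generated module $X$,
\begin{equation}\label{eq:GM}
\RHom_A(X,\mathcal Y)=\RHom_A(\Gamma_\m X,\Gamma_\m\mathcal Y).
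\end{equation}
Consequently, if $H^i_\m(\mathcal Y)=0$ for $i<e$, then
\begin{equation}\label{eq:Ext}
\Ext^i_A(X,\mathcal Y)=0\quad\text{for }i<e-\dim X.
\end{equation}

Let $V_F\subset F^\times/F^{\times p}$ be the finite group of classes whose valuations are all divisible by $p$.

\begin{prop}\label{prop:conn}
Suppose that $V_F\to\bigoplus_{v\in Q_n}k_v^\times\otimes\F_p$ is injective for almost all $n$. Then $\dim Z_Q\le|Q|-2$, and $U_Q$ is not a union of two disjoint nonempty closed subsets.
\end{prop}
\begin{proof}
At a Steinberg place, a diagonal lift has $a'^2=0$. So, up to nilpotents, $Z_Q$ parametrizes characters unramified outside $Q$. By class field theory and the hypothesis, the homomorphisms $G_F\to\F_p$ unramified outside $Q_n$ form a space of dimension $|Q|-d+1$. Hence $\dim Z_Q\le|Q|-d+2\le|Q|-2$.

Put $\mathcal Y=\cone(\Gamma_cK\to K)_0$. This complex of $P_0$-modules has finitely generated homology supported on $\Spec R_Q$. By Lemma \ref{lem:wt}(2), $H^0(\mathcal Y)$ is a quotient of $R_Q$ that agrees with $R_Q$ over $U_Q$. By Lemma \ref{lem:wt}(1),(3) and \eqref{eq:cone}, $H^i_\m(\mathcal Y)=0$ for $i<|Q|$. Then \eqref{eq:Ext} gives $H^i_{Z_Q}(\mathcal Y)=0$ for $i\le1$, so
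\[
H^0(\mathcal Y)=H^0(\Spec P_0\smallsetminus Z_Q,\mathcal Y).
\]

A decomposition $U_Q=U_1\sqcup U_2$ into closed sets splits the right side as a direct sum. We can then write $1=e_1+e_2$ in $H^0(\mathcal Y)$, with $e_1$ vanishing on $U_2$ and $e_2$ vanishing on $U_1$. Since $R_Q$ is local, one of $e_1,e_2$ is a unit. So one of $U_1,U_2$ is empty.
\end{proof}

\subsection{The local structure at an irreducible point}

\begin{prop}\label{prop:TW}
Let $\p\in U_Q$ have dimension one. There is a Taylor--Wiles set $Q'=Q\sqcup Q^+$, with $\sigma_v$ regular at $\p$ for all $v\in Q^+$, such that $\dim(R_{Q'})_\p\le|Q'|$, and such that $(R_{Q'})_\p$ is a domain if equality holds.
\end{prop}
\begin{proof}
Put $W=\ad^0\rho_\p$, $W_L=W\otimes L$ and $W_m=W/\varpi^m$. Terms written $O(1)$ are bounded independently of $m$.

\emph{Choice of $Q^+$.} Let $y$ be a cocycle on $G_Q$ with values in $W_L(1)$. Suppose that $\tr(y(g)\rho_\p(g))=0$ for all regular $g\in\ker\kappa$, and hence for all $g\in\ker\kappa$. The deformation $(1+\epsilon y)\rho_\p$ of the absolutely irreducible representation $\rho_\p|_{\ker\kappa}$ then has constant trace, so it is trivial. By inflation--restriction, $y$ is a coboundary.

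This trace vanishes whenever $y(g)\in(g-1)W_L$. We can therefore choose finitely many regular $g_v\in\ker\kappa$ for which
\[
H^1(G_Q,W_L(1))\longrightarrow\bigoplus_vW_L/(g_v-1)W_L
\]
is injective. Let $Q^+$ consist of sequences with these limiting Frobenius elements.

The kernel of the same map for $W_m(1)$ has length $O(1)$. Indeed, consider tuples $(y,(w_v))$, where $y$ is a cocycle in $W(1)\otimes X$ and $y(g_v)=(g_v-1)w_v$. As a functor of the finitely generated $\cO$-module $X$, they are represented by a finitely generated $\cO$-module. Its rank is $3+|Q^+|$, by the injectivity above. For $X=\cO/\varpi^m$, the tuples in which $y$ is a coboundary already have length $(3+|Q^+|)m+O(1)$.

\emph{A Selmer group.} Put $T=\mathcal S\cup Q$ and $h^0=\sum_{v\in T}\dim W_L^{\sigma_v,\tau_v}$. Consider the Selmer group of $W_m$ over $F$ whose local condition is zero at $\mathcal S\cup Q_n$, flat above $p$, unrestricted at $Q_n^+$, and unramified elsewhere. For almost all $n$, its dual Selmer group lies in the kernel just bounded.

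In the Greenberg--Wiles formula \cite[\S2.3]{DDT}, the places above $p$ contribute $dm$ and the real places contribute $-dm$. The places in $T$ contribute $-h^0m+O(1)$, and each place in $Q^+$ contributes $m+O(1)$. The global terms are $O(1)$. So the Selmer group has length
\begin{equation}\label{eq:Sel}
(|Q^+|-h^0)m+O(1).
\end{equation}

\emph{The tangent space.} Let $\hat R$ be the completed local ring of $R_{Q'}\widehat\otimes_{\Z_p}\cO$ at the kernel of its map to $\cO$. It has residue field $L$, and its tangent space is spanned by continuous $\Z_p$-derivations $R_{Q'}\to\cO$. By \eqref{eq:torsor}, a nonzero multiple of such a derivation extends to $S_{Q'}$ and gives a cocycle on $G_{Q'}$. Since traces generate $R_{Q'}$, this embeds the tangent space in $H^1(G_{Q'},W_L)$.

Consider the subspace of tangent vectors whose classes are trivial at $T$. A sufficiently small lattice in it reduces modulo $\varpi^m$ into the Selmer group above. Also, $H^1(G_{Q'},W)$ is finitely generated, and its quotient by $\varpi^m$ injects into $H^1(G_{Q'},W_m)$. By \eqref{eq:Sel}, the subspace has dimension at most $|Q^+|-h^0$.

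Adjoin $3|T|$ formal variables to $\hat R$, giving an element of the formal group of $\mathrm{SL}_2$ for each $v\in T$. Use these elements to conjugate the pairs $(X,Y)$ at the places in $T$. This makes the enlarged ring an algebra over a completed local ring of $\prod_{v\in T}V_v$ over $L$. By \S\ref{ss:local}, the latter is a normal domain of dimension $3|T|+|Q|$. The relative tangent space has dimension at most $(|Q^+|-h^0)+h^0$. So the enlarged ring is a quotient of a domain of dimension $3|T|+|Q'|$. Hence $\dim\hat R\le|Q'|$, and $\hat R$ is a domain if equality holds.

\emph{Descent to $R_{Q'}$.} Put $A=(R_{Q'})_\p$. If $p\notin\p$, then $\hat R$ is faithfully flat over $A$ and has the same dimension, so we are done.

If $p\in\p$, then $\hat R$ is faithfully flat over $A/p$, and $\dim\hat R=\dim A/p+1$. So $\dim A\le|Q'|$. If equality holds, $A/p$ is a domain of dimension $|Q'|-1$. A prime $\q\subset A$ of dimension $|Q'|$ then lies in $pA$ and does not contain $p$. Thus $\q=p\q$, and $\q=0$.
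\end{proof}

\subsection{Patched modular forms}
Let $D$ be the totally definite quaternion algebra over $F$ whose finite ramified places are those in $\mathcal S$. For $v\in Q_n$, let $\Delta_v$ be the maximal $p$-quotient of $k_v^\times$, and let $\delta_v$ be the generator corresponding to $\tau_v$. Let $U_1(v)$ be the kernel of the map from the Iwahori subgroup $U_0(v)$ to $\Delta_v$ given by the ratio of the diagonal entries. Use the units of a maximal order at all other places. Let $N_{Q_n}$ be the Eisenstein localization of the module of functions
\[
D^\times\backslash(D\otimes_F\mathbb A_{F,f})^\times/\mathbb A_{F,f}^\times U_1(Q_n)\longrightarrow\Q_p/\Z_p.
\]

The ring $R_{Q_n}$ acts on $N_{Q_n}$. The only one-dimensional automorphic representation that occurs is the trivial one, which corresponds to $\kappa\oplus1$. The element $y_v=\tr\rho(\tau_v)-2$ acts as $\delta_v+\delta_v^{-1}-2$. The group $D^\times/F^\times$ has no element of order $p$, because $[F(\zeta_p):F]>2$. So $\prod_v\Delta_v$ acts freely on the double cosets, and the dual of $N_{Q_n}$ is free over $\Z_p[\prod_v\Delta_v]$.

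Put $\Lambda=\Z_p\lb y_v:v\in Q\rb$, a ring of dimension $e=|Q|+1$. Let $\mathbf N_Q$ be the $\m_\Lambda$-power torsion in the ultraproduct of the $N_{Q_n}$. Since $|\Delta_{v_n}|\to\infty$, the freeness shows that $\mathbf N_Q$ is injective over $\Z_p\lb\delta_v-1:v\in Q\rb$. That ring is finite free over $\Lambda$, so $\mathbf N_Q$ is also injective over $\Lambda$.

We have no bound on the ranks of the $N_{Q_n}$ over their group rings, so we work with local cohomology. The ultraproduct of the $R_{Q_n}$ is a local ring with finitely generated maximal ideal $\m$ and completion $R_Q$. The \v Cech cohomology groups $H^i_\m(\mathbf N_Q)$ are therefore $R_Q$-modules. Write $\vee$ for Matlis duality, and put
\[
M_Q=H^0_\m(\mathbf N_Q)^\vee.
\]
The constant functions show that $M_Q\ne0$. Call $\q\in\Spec R_Q$ \emph{automorphic} if $(H^i_\m(\mathbf N_Q)^\vee)_\q\ne0$ for some $i$. Any prime containing an automorphic prime is automorphic.

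\begin{lem}\label{lem:level}
Let $Q'=Q\sqcup Q^+$ and $\q\in\Spec R_Q$.
\begin{enumerate}
\item If $\q$ is automorphic for $Q$, then it is automorphic for $Q'$.
\item Suppose that $\tr\rho(\sigma_v)^2-4\notin\q$ for all $v\in Q^+$. If $M_{Q'}\otimes k(\q)\ne0$, then $M_Q\otimes k(\q)\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathbf N'\subset\mathbf N_{Q'}$ be the common kernel of the $\delta_v-1$ for $v\in Q^+$. It is the patched module with level $U_0(v)$ at $Q^+$. It is obtained from $\mathbf N_{Q'}$ by taking kernels of surjective endomorphisms one at a time. It has $\mathbf N_Q$ as a direct summand, since $p\nmid q_v+1$. The long exact sequences of local cohomology now give (1).

For (2), note that $y_v\in\q$ and $(\delta_v-1)^2=\delta_vy_v$ for $v\in Q^+$. So $H^0_\m(\mathbf N')^\vee\otimes k(\q)\ne0$.

At finite level, let $i$ be the sum of the two degeneracy maps into level $U_0(v)$, and let $i^*$ be the pair of trace maps. Then $i^*i=\sm{q_v+1}{T_v}{T_v}{q_v+1}$, and
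\[
i\circ\mathrm{adj}(i^*i)\circ i^*=(1+q_v)^2-\tr\rho(\sigma_v)^2.
\]
This can be checked in characteristic zero, where it is clear on old forms and both sides kill new forms. So the product of these elements over $Q^+$ acts on $\mathbf N'$ by a map that factors through a sum of copies of $\mathbf N_Q$. Its limit in $R_{Q'}$ is a unit at $\q$, which proves (2).
\end{proof}

\begin{lem}\label{lem:big}\leavevmode
\begin{enumerate}
\item There is an automorphic prime of $R_Q$ of dimension at least $|Q|+1$.
\item Let $\p\in U_Q$ be automorphic of dimension one. Then $M_Q\otimes k(\q)\ne0$ for every prime $\q\subset\p$ of $R_Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\Lambda$-algebra surjections from one power series ring $A$ over $\Lambda$ onto all the $R_{Q_n}$. Then $A$ acts on $\mathbf N_Q$ and surjects onto $R_Q$. The complex $\cC=(\Gamma_\m\mathbf N_Q)^\vee$ of $A$-modules is bounded and derived complete. It lies in cohomological degrees $\le0$, and $H^0(\cC)=M_Q$.

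Since $\mathbf N_Q$ is an $\m_\Lambda$-power torsion injective $\Lambda$-module, $\F_p\otimes^L_\Lambda\mathbf N_Q$ lies in homological degree $e$. So $\Ext^i_A(\F_p,\cC)=\mathrm{Tor}^A_i(\F_p,\mathbf N_Q)^\vee$ vanishes for $i<e$. Hence $H^i_\m(\cC)=0$ for $i<e$.

Let $\p$ be any automorphic prime. Let $H^{-j}(\cC_\p)$ be the lowest nonzero cohomology group, and let $\q_0\subset\p$ be one of its associated primes. Then $\q_0$ is an automorphic prime of $R_Q$, and $\Ext_A^{-j}(A/\q_0,\cC)\ne0$. By \eqref{eq:Ext},
\begin{equation}\label{eq:dimq}
\dim A/\q_0\ge e+j.
\end{equation}
Taking $\p=\m$ proves (1).

For (2), Lemma \ref{lem:level} lets us replace $Q$ by the set $Q'$ of Proposition \ref{prop:TW}. Then \eqref{eq:dimq} forces $j=0$ and $\dim A/\q_0=e$, and $(R_Q)_\p=(A/\q_0)_\p$ is a domain. In particular $\cC_\p=(M_Q)_\p$.

Choose a nonzero morphism $\varphi:A/\q_0\to\cC$. The complexes $\Gamma_\m(A/\q_0)$ and $\Gamma_\m\cC$ lie in cohomological degrees $\le e$ and $\ge e$. So $H^e_\m(\varphi)\ne0$, by \eqref{eq:GM}.

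Put $t=\dim A-e$. Since $A$ is complete and regular, local duality gives $\Hom(\mathcal Y,A[t])=H^e_\m(\mathcal Y)^\vee$ for every complex $\mathcal Y$. Hence there is $\psi:\cC\to A[t]$ such that $\psi\varphi$ is a nonzero element of $\Omega=\Ext^t_A(A/\q_0,A)$. The canonical module $\Omega$ is torsion-free over $A/\q_0$, so $\psi_\p\ne0$.

As $\q_0$ kills $(M_Q)_\p$, and $\Ext^i_A(A/\q_0,A)=0$ for $i<t$, adjunction turns $\psi_\p$ into a nonzero homomorphism $(M_Q)_\p\to\Omega_\p$. Its image is a nonzero finitely generated torsion-free $(R_Q)_\p$-module. All fibres of this image are nonzero, and so are those of $(M_Q)_\p$.
\end{proof}

\begin{prop}\label{prop:mod}
Every $\p\in U_\emptyset$ of dimension one has residue characteristic zero and comes from a cuspidal Hilbert eigenform of parallel weight $2$.
\end{prop}
\begin{proof}
The Kummer extension of $F(\zeta_p)$ defined by $V_F$ is linearly disjoint from $F(\zeta_{p^\infty})$. So there are elements of $\ker\kappa$ that generate its Galois group. By Lemma \ref{lem:image}, we can take them regular at $\p$. Let $Q$ have these limiting Frobenius elements. Proposition \ref{prop:conn} applies to $Q$.

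Since $\dim Z_Q\le|Q|-2$, Lemma \ref{lem:big}(1) gives an automorphic prime in $U_Q$. Every nonempty closed subset of $U_Q$ contains a prime of dimension one. So Lemma \ref{lem:big}(2) shows that some irreducible component of $U_Q$ has an automorphic generic point. It also shows that this property passes from one component to any other that meets it. By connectedness, all of $U_Q$ is automorphic.

In particular $M_Q\otimes k(\p)\ne0$, and $M_\emptyset\otimes k(\p)\ne0$ by Lemma \ref{lem:level}(2). But $M_\emptyset$ is a finite free $\Z_p$-module of automorphic forms on $D^\times$, and $\rho_\p$ is irreducible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}\label{ss:generic}
Let $F$ and $R$ be as in the introduction, and let $\p\subset R$ be a prime of dimension one not containing $BC$.

Choose a soluble totally real extension of $F$ in which the places above $p$ split and those dividing $\n$ have residue degrees divisible by $p-1$ \cite[Lem.~4.1.2]{CHT}. Then make two totally real quadratic extensions in which all places above $\n p$ split, and call the result $F'$. Its degree is even and at least $4$.

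The set $\mathcal S$ of places away from $p$ where $\rho_\p|_{G_{F'}}$ ramifies has even cardinality. At these places \eqref{eq:USmatrix} gives the Steinberg condition. The restriction is irreducible by Lemma \ref{lem:image}, so it defines a prime of dimension one in $U_\emptyset$ over $F'$. By Proposition \ref{prop:mod} and soluble descent, $p\notin\p$, and $\rho_\p$ comes from a cuspidal representation $\pi$ of parallel weight $2$ over $F$.

Together with Lemma \ref{lem:red}(1), this shows that $R/p$ has no prime of dimension one. So $R$ is finite over $\Z_p$. By local-global compatibility, $\pi$ has trivial central character, conductor dividing $\n$, and sign $\ve_v$ at each prime of its conductor. So it contributes to $\bT$. The reducible points of $R[1/p]$ come from Eisenstein series. Thus $R[1/p]$ and $\bT[1/p]$ have the same points.

It remains to show that $R[1/p]$ is reduced. At reducible points this follows from Lemma \ref{lem:red}(1),(2). At $\p$ as above, \eqref{eq:torsor} embeds the tangent space in $H^1(G,\ad^0\rho_\p\otimes L)$. The classes that occur are crystalline above $p$. They are unramified at the other finite places, because the local components of $\pi$ are generic. Newton and Thorne \cite{NT} prove that $H^1_f(F,\ad\rho_\pi)=0$ for every regular algebraic cuspidal $\pi$ on $\mathrm{GL}_2$ over $F$ without complex multiplication. This applies by Lemma \ref{lem:image}, so the tangent space is zero. \qed

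\section{The torsion in $R$}\label{sec:tors}

For the rest of the paper, $R$ is the ring of the introduction and $s$ is the number of critical primes. The complex $K$ is now a graded-commutative differential algebra with $H_0(K)=S$.

\subsection{The reciprocity cycle}

\begin{lem}\label{lem:z}
There is a cycle $z\in K_1$ of weight $1$ with the following properties.
\begin{enumerate}
\item At each critical prime, the coefficient of $e_5$ in $z$ is a unit.
\item In case (b) of Theorem \ref{thm:main}, some generator of $K'$ has a unit coefficient in $z$. If every prime dividing $\n$ is critical, none does.
\item The ideal of $S$ generated by the coefficients in $z$ of the generators of $K'$ contains $B$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $v$, choose homogeneous preimages in $(K_v)_1$ of $o_v$ and of a set of generators of $I_v^u$. Denote the first by $\hat o_v$. Proposition \ref{prop:pres}(1),(3) gives a cycle
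\[
z=\sum_v\hat o_v+(\text{a combination of the chosen preimages with coefficients in }\M).
\]

If $q_v\equiv1\pmod p$, we may take $o_v$ to be a unit multiple of $r_v$. At a critical prime, $e_5$ is the only basis element of degree $1$ and weight $1$, and $\M I_v\subset\M^3$. So (1) follows from \eqref{eq:rv}.

The element $\hat o_v$ has a unit coefficient exactly when $o_v\notin\M I_v$. If $S_v$ is free, its lift is unobstructed and $o_v\in\M I_v$.

Now let $v$ be as in case (b), and write $S_v=P'/(f)$ with $f=(u-q)b'$, as in \eqref{eq:hyp}. Over $P'/\M f$, the evident matrices fail the relation $\Phi\Theta\Phi^{-1}=\Theta^q$ by the upper right entry $(u^2/q-q)b'$. This is a unit multiple of $f$. Changing the upper right entries of $\Phi$ and $\Theta$ by multiples of $f$ does not alter it. So the weight one obstruction is nonzero, and $o_v\notin\M I_v$. This proves (2).

Let $v$ be auxiliary with $q_v\equiv1\pmod p$. Then $I_v=(a',b',c')$ is generated by variables, and $I_v^u\subset\M I_v$. So all the chosen preimages lie in $\M K_v$. By \eqref{eq:rv}, we can choose $\hat o_v$ so that the Koszul generator for $a'$ has as coefficient a unit multiple of the local variable $b$, modulo $\M^2$. The same is then true in $z$. These coefficients generate $B$, by ($\Sigma$2) and Nakayama's lemma.
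\end{proof}

\subsection{The twisted complex}
Give an element of $K$ of homological degree $i$ and weight $w$ the \emph{twisted degree} $i-2w$. Both $\partial$ and multiplication by $z$ lower it by one, and $(\partial+z)^2=0$. Put
\[
\cK=(K,\partial+z),\qquad\cL=\cK/(\text{terms of positive weight}).
\]
Homology of these complexes is indexed by twisted degree. In degrees $0$ and $1$ the complex $\cL$ has only terms of weight zero, so
\[
H_0(\cL)=R.
\]

Replacing $K$ by $\Gamma_\fa P\otimes_PK$ defines $\Gamma_\fa\cK$ and $\Gamma_\fa\cL$ for each homogeneous ideal $\fa$. Only finitely many weights occur in a given twisted degree. So these constructions respect graded quasi-isomorphisms and triangles in the first factor, such as \eqref{eq:MV} and \eqref{eq:cone}.

\begin{prop}\label{prop:bounds}
The homology of $\cK$ is an $S$-module killed by $B$. Hence $\Gamma_b\cK\simeq\cK$ and $\Gamma_\M\cK\simeq\Gamma_\fc\cK$. Moreover,
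\[
H_j(\cK)=0\ \text{ for }j<d+s-1,\qquad H_j(\Gamma_\M\cK)=0\ \text{ for }j>d-s-2.
\]
In case (b) of Theorem \ref{thm:main}, $\cK$ is contractible.
\end{prop}
\begin{proof}
For $y\in K_1$, multiplication by $y$ is a null-homotopy of the scalar $\partial y$. Contraction against a generator of $K'$ is a null-homotopy of the coefficient of that generator in $z$. With Lemma \ref{lem:z}(2),(3), this proves the first and last assertions.

Regard $\cK$ as a finite free differential graded module over $P$, using twisted degrees. Split off the unit entries of its differential one at a time. This gives
\[
\cK=\cK^{\min}\oplus(\text{contractible}),
\]
where $\cK^{\min}$ is free on a lift of a basis of $H(\cK/\M\cK)$, and its differential has entries in $\M$.

On $\cK/\M\cK$ the differential is multiplication by $z$, so the homology is a tensor product of local factors. The generators of $K'$ of weights $1,0,-1$ have twisted degrees $-1,1,3$. So $K'$ contributes twisted degrees between $-r_+$ and $r_0+3r_-$.

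At a critical prime, multiplication by $e_5$ cancels $1$ against $e_5$, and $f_5$ against $g$. The remaining basis elements have these twisted degrees:
\[
f_4:\ 0,\qquad e_1,e_2,e_3:\ 1,\qquad f_1,f_2,f_3:\ 2,\qquad e_4:\ 3.
\]
Thus the basis of $\cK^{\min}$ has twisted degrees between $-r_+$ and $r_0+3r_-+3s$.

The complex $\Gamma_bP$ lies in homological degree $-n_+$ and weights $\le-n_+$. By \eqref{eq:count}, $\Gamma_b\cK$ therefore lies in twisted degrees at least
\[
n_+-r_+=d+s-1.
\]
The complex $\Gamma_\fc P$ lies in homological degree $-1-n_0-n_-$ and weights $\ge n_-$. So $\Gamma_\fc\cK$ lies in twisted degrees at most
\[
(-1-n_0-3n_-)+(r_0+3r_-+3s)=d-s-2.\qedhere
\]
\end{proof}

Let $\bar f_1,\dots,\bar f_{r_0}\in\Z_p\lb x\rb$ be the images of the weight zero relations of $K'$. For each critical $v$, let $a_v'\in\Z_p\lb x\rb$ be the image of the local variable $a'$.

\begin{lem}\label{lem:Eis}
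The complex $\Gamma_c\cL$ is quasi-isomorphic to the Koszul complex $\Kos(\bar f,a')$ over $\Z_p\lb x\rb$, and $H_0(\Gamma_c\cL)\cong\Z_p[\Cl]$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:wt}(2), $\Gamma_c\cL\simeq(\Gamma_cK)_0$. This is spanned over $\Z_p\lb x\rb$ by the products of $\prod_kc_k^{-1}$ with the basis elements of $K$ of weight $-n_-$. Such a basis element contains every generator of $K'$ of weight $-1$, any set of generators of weight $0$, and one of $e_4,f_5$ at each critical prime. Since the coefficient of $e_4$ in $\partial f_5$ is $\pm2a'$, we get the stated Koszul complex. The ring $\Z_p\lb x\rb/(\bar f,a')$ represents the diagonal lifts $\kappa\chi\oplus\chi^{-1}$ with $\chi$ unramified everywhere.
\end{proof}

\subsection{A formula for the torsion}
By Theorem \ref{thm:generic}, every homology group of $\cK$, $\cL$ and $\Gamma_c\cL$ is finitely generated over $\Z_p$. For a complex $\mathcal Y$ of $P_0$-modules with this property, $\Gamma_\m\mathcal Y=\Gamma_{(p)}\mathcal Y$. So there are exact sequences
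\begin{equation}\label{eq:UC}
0\to H_{j+1}(\mathcal Y)\otimes\Q_p/\Z_p\to H_j(\Gamma_\m\mathcal Y)\to H_j(\mathcal Y)_\tors\to0.
\end{equation}
Put $\cL^0=\cone(\Gamma_c\cL\to\cL)$.

\begin{prop}\label{prop:tors}
There is an isomorphism
\[
R_\tors\cong\ker\big(H_{-1}(\Gamma_\fc\cK)\to H_{-1}(\Gamma_\fc\cL)\big).
\]
If $H_{-1}(\Gamma_\fc\cK)=0$, then $H_0(\cL^0)$ is also torsion-free.
\end{prop}
\begin{proof}
We examine the terms of \eqref{eq:MV} applied to $\cL$.

By Lemma \ref{lem:wt}(1) and Proposition \ref{prop:bounds}, $\Gamma_\fb\cL\simeq\Gamma_\fb\cK\simeq\Gamma_\m\cK$. We have $H_j(\cK)=0$ for $j\le0$. Indeed, either $d+s\ge2$, or else $F=\Q$ and $s=0$, in which case (b) holds. By \eqref{eq:UC}, $H_0(\Gamma_\fb\cL)$ is divisible and $H_{-1}(\Gamma_\fb\cL)=0$.

By Lemma \ref{lem:Eis} and \eqref{eq:UC}, $H_0(\Gamma_\fc\cL)$ is divisible.

By Lemma \ref{lem:wt}(3), the positive weight part of $\Gamma_\M\cK$ lies in twisted degrees $\le-3$. Hence
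\[
H_{-1}(\Gamma_\M\cL)=H_{-1}(\Gamma_\M\cK)=H_{-1}(\Gamma_\fc\cK).
\]
We claim that this group has finite exponent. By Lemma \ref{lem:red}(2), a power of $p$ kills each $c_k$ in $S/BS$, and so kills the homology of each $\cK[1/c_k]$. Therefore
\begin{equation}\label{eq:bounded}
\text{a power of $p$ kills the homology of }\cone(\Gamma_\M\cK\to\Gamma_\fb\cK).
\end{equation}
Since $H_{-1}(\Gamma_\fb\cK)=0$, the claim follows.

Now \eqref{eq:MV} shows that $H_0(\Gamma_\m\cL)$ maps onto the group in the statement, with divisible kernel. That group has finite exponent, so it is the quotient of $H_0(\Gamma_\m\cL)$ by its maximal divisible subgroup. By \eqref{eq:UC}, this quotient is $R_\tors$.

If $H_{-1}(\Gamma_\M\cL)=0$, then \eqref{eq:cone} shows that $H_0(\Gamma_\m\cL^0)$ is a quotient of the divisible group $H_0(\Gamma_\fb\cL)$. So $H_0(\cL^0)$ is torsion-free, by \eqref{eq:UC}.
\end{proof}

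\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:main}
By Theorem \ref{thm:generic} and Proposition \ref{prop:tors}, it suffices to show that $H_{-1}(\Gamma_\M\cK)=0$. In case (a) we have $d-s-2<-1$, and in case (b) the complex $\cK$ is contractible. So Proposition \ref{prop:bounds} settles both.

In case (c) we have $s=1$. Thus $H_j(\cK)=0$ for $j<d$, and $H_j(\Gamma_\M\cK)=0$ for $j>d-3$. By \eqref{eq:bounded} and \eqref{eq:UC}, every $H_j(\cK)$ is then a finite group.

By Lemma \ref{lem:red}(3), some $c_0\in P_{-1}$ generates $C$. It has twisted degree $2$. Let $\mathcal Y$ be the cone of multiplication by $c_0$ on $\cK$. Its homology is $\M$-power torsion, so $\mathcal Y\simeq\Gamma_\M\mathcal Y$. The two bounds above show that $H_j(\mathcal Y)=0$ for $j<d$ and for $j>d$.

The kernel of
\[
c_0:H_j(\Gamma_\M\cK)\longrightarrow H_{j+2}(\Gamma_\M\cK)
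\]
is a quotient of $H_{j+3}(\mathcal Y)$. Since $d$ is odd, this map is injective for every odd $j$. The groups vanish for large $j$, so they vanish for $j=-1$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
Here $s=d-1$, so the upper bound in Proposition \ref{prop:bounds} is exactly $-1$. We compute the map of Proposition \ref{prop:tors} in this top degree.

By Lemma \ref{lem:z}(2), no generator of $K'$ has a unit coefficient in $z$. So $\cK^{\min}$ has exactly one basis element $\eta$ of the largest twisted degree $r_0+3r_-+3s$. Modulo $\M$ it is homologous to the product $\bar\eta$ of all the generators of $K'$ of weights $0$ and $-1$ and all the elements $e_4$.

Let $\mathcal E$ be the weight $n_-$ part of the top local cohomology of $P$ along $\fc$. It is the injective hull of $\F_p$ over $\Z_p\lb x\rb$. Let $\xi$ generate its socle. Then $\xi$ is killed by every homogeneous element of $\M$ of weight $\le0$.

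The term of $\Gamma_\fc\cK^{\min}$ in degree $-1$ is $\mathcal E\eta$, and there are no terms of higher degree. Since $\eta$ has maximal degree, the coefficients of its differential have weight $\le0$. So $\xi\eta$ is a cycle, and it generates the socle of $H_{-1}(\Gamma_\fc\cK)\subset\mathcal E\eta$.

Its image in $\Gamma_\fc\cL$ is $\xi\bar\eta$, because all its other terms have positive weight. By Proposition \ref{prop:tors}, $R$ is torsion-free if and only if $\xi\bar\eta$ is not a boundary in $\mathcal E\otimes\Kos(\bar f,a')$.

Let $u_1,\dots,u_{r_0}$ and $u'_v$ be the Koszul generators for the $\bar f_i$ and the $a'_v$. Under Lemma \ref{lem:Eis}, $\xi\bar\eta$ corresponds to $\xi\,u_1\cdots u_{r_0}$. The Matlis dual complex is the exterior algebra over $\Z_p\lb x\rb$ on the dual basis, with differential given by multiplication by $\sum\bar f_iu_i^*+\sum a'_vu_v'^*$. Our element is not a boundary exactly when some cocycle in this algebra has a unit coefficient on $u_1^*\cdots u_{r_0}^*$. We claim that such a cocycle exists if and only if
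\begin{equation}\label{eq:member}
a'_v\in(\bar f_1,\dots,\bar f_{r_0})\quad\text{for all }v\mid\n.
\end{equation}
Given the cocycle, the coefficient of $u_1^*\cdots u_{r_0}^*u_v'^*$ in its coboundary yields \eqref{eq:member}. Conversely, if $a'_v=\sum_im_{vi}\bar f_i$, then $\prod_i(u_i^*+\sum_vm_{vi}u_v'^*)$ is such a cocycle.

It remains to interpret \eqref{eq:member}. On diagonal lifts, the ideal $I_v^u$ at a critical prime is generated by $\Theta_{11}^{q_v-1}-1$, which lies in $(p,x)a'_v$. The quotient of $\Z_p\lb x\rb/(\bar f)$ by these elements represents characters unramified outside $\n$. So it is the group ring of the $p$-part of the ray class group modulo $\n$.

By Nakayama's lemma, \eqref{eq:member} holds if and only if all the $a'_v$ vanish in this group ring. That means that the $p$-part of the ray class group equals $\Cl$, or equivalently that \eqref{eq:reg} is surjective. Both sides of \eqref{eq:reg} have dimension $d-1$, so Theorem \ref{thm:generic} completes the proof. \qed

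\subsection{Proof of Theorem \ref{thm:index}}
Let $\theta\in R$ be the image of the generator of $H_0(\Gamma_c\cL)$ given by Lemma \ref{lem:Eis}. Then $H_0(\cL^0)=R/(\theta)$. This ring is torsion-free, by \S\ref{ss:main} and Proposition \ref{prop:tors}.

The element $\theta$ is killed by $BC$, so it vanishes at the cuspidal points of $R[1/p]$. At an Eisenstein point the localization of $C$ is zero, by Lemma \ref{lem:red}(2). So each $K[1/c_k]$ is acyclic there, and hence so is $\cL^0$. It follows that
\[
R/(\theta)=\bT^0,\qquad\bT^0/I^0=\Z_p/\lambda(\theta).
\]

To compute $\lambda(\theta)$, change base along the map $P\to\Z_p[c]$ that sends $b$ to $0$ and $x$ to $\lambda(x)$. The relations of weights $0$ and $1$ become zero. There are $r_-+s=n_-$ relations of weight $-1$. They become linear forms $Ac$, where $A$ is a square matrix over $\Z_p$ that presents $C\otimes_\lambda\Z_p$.

There are maps of differential algebras
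\[
K\otimes_P\Z_p[c]\longleftarrow\Kos(Ac)\longrightarrow\Kos(c),
\]
and all three have $H_0$ equal to $\Z_p$ in weight zero. For each of the two Koszul complexes, the weight zero part of $\Gamma_c$ is free on the product of $\prod_kc_k^{-1}$ with the top exterior element. The left map carries this generator to the generator of Lemma \ref{lem:Eis}. The right map carries it to $\det A$ times the corresponding generator.

Finally, $\Gamma_c\Kos(c)\to\Kos(c)$ is a quasi-isomorphism. So $\lambda(\theta)$ is a unit multiple of $\det A$. Thus $\bT^0/I^0$ has the same order as $C\otimes_\lambda\Z_p$, and Lemma \ref{lem:red}(3) gives the result. \qed

\end{document}
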